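\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\re}{Re}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\WP}{\mathrm{WP}}

\title{Triangle Inequalities for Volumes of Quasi-Fuchsian 3-Manifolds via Doubling}
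\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Agol asked whether the renormalized volume $V$ of quasi-Fuchsian manifolds is a metric on Teichm\"uller space, and Masai showed that it is not. We prove that it becomes one after an explicit reparametrization: $V=3\pi|\chi|\log\cosh d_V$, where $d_V$ is a metric. It follows that $\sqrt V$ is a metric, while no higher power of $V$ is. Up to explicit factors, the length metric of $d_V$ is the Weil--Petersson metric, and its stable translation lengths on pseudo-Anosov classes are the volumes of their mapping tori.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction section}

In what follows, $S$ is a closed oriented surface of genus $g\geq 2$, $\cT$ is its Teichm\"uller space, and
\[
c:=3\pi|\chi(S)|.
\]
For $X,Y\in\cT$, we write $M(X,Y)$ for the quasi-Fuchsian manifold whose conformal boundary consists of $X$ and the mirror image of $Y$. Its renormalized volume is denoted $V(X,Y)$, and is normalized to vanish on Fuchsian manifolds. Hyperbolic metrics $\rho|dz|$ have curvature $-1$. The Weil--Petersson distance $d_{\WP}$ comes from the norm dual to $\|\varphi\|_2^2=\int_X|\varphi|^2\rho^{-2}\,dx\,dy$ on holomorphic quadratic differentials.

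The volume of $M(X,Y)$ has long been known to behave like a distance between its two ends. Brock \cite{Brock} proved that the volume of the convex core agrees with $d_{\WP}(X,Y)$ up to additive and multiplicative constants. Schlenker \cite{Schlenker} proved that $V$ differs from the volume of the convex core by a bounded amount, and that
\begin{equation}\label{Schlenker bound}
V(X,Y)\leq 3\sqrt{\pi(g-1)}\;d_{\WP}(X,Y).
\end{equation}
Kojima and McShane \cite{KM} and Brock and Bromberg \cite{BB} used these results to bound the volumes of mapping tori. Moreover, $V$ is smooth, symmetric and nonnegative, and it vanishes only on the diagonal \cite{KS,BBB}.

Agol asked whether $V$ is actually a metric on $\cT$ \cite[Problem 5.7]{DHM}. Masai \cite[Thm.~7.2]{Masai} showed that the triangle inequality fails. As a substitute, he introduced the possibly asymmetric distance $\sup_Z\,(V(X,Z)-V(Y,Z))$, and proved that its translation lengths are the volumes of mapping tori.

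That substitute involves the volumes of infinitely many manifolds other than $M(X,Y)$. What is left of Agol's question is whether $V$ is a distance measured on the wrong scale, that is, whether $f\circ V$ is a metric for some homeomorphism $f$ of $[0,\infty)$. We answer this affirmatively. Our main result, Theorem \ref{Main theorem}, is that
\[
d_V(X,Y):=\arccosh\left(e^{V(X,Y)/c}\right)
\]
is a metric on $\cT$. Equivalently, any three points of $\cT$ satisfy
\begin{equation}\label{three point inequality}
V(X,Z)\leq V(X,Y)+V(Y,Z)+c\log\left(1+\sqrt{\big(1-e^{-2V(X,Y)/c}\big)\big(1-e^{-2V(Y,Z)/c}\big)}\right).
\end{equation}

\begin{example}
Let $g=2$, so that $c=6\pi$, and suppose that $V(X,Y)=V(Y,Z)=v$. Then \eqref{three point inequality} reads $V(X,Z)\leq c\log(2e^{2v/c}-1)$. For $v=1$, $10$ and $100$, this bounds $V(X,Z)$ by $3.81$, $29.49$ and $213.07$ respectively. The bound is asymptotic to $4v$ when $v$ is small and to $2v$ when $v$ is large.
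\end{example}

We deduce that $V^\alpha$ is a metric exactly when $0<\alpha\leq 1/2$. We also show that the length metric of $d_V$ is $d_{\WP}/\sqrt{2c}$, which gives
\[
V(X,Y)\leq c\log\cosh\frac{d_{\WP}(X,Y)}{\sqrt{2c}}\leq\min\left\{\tfrac14\,d_{\WP}(X,Y)^2,\ \sqrt{3\pi(g-1)}\;d_{\WP}(X,Y)\right\}.
\]
The constant $1/4$ is sharp, and the linear bound improves \eqref{Schlenker bound} by a factor of $\sqrt3$. At large scale, the stable translation length of a pseudo-Anosov class in the metric $c\,d_V$ is the volume of its mapping torus.

The reparametrization $v\mapsto\arccosh(e^{v/c})$ has the extreme possible order of growth both at $0$ and at infinity, and $c$ cannot be replaced by a constant that is sublinear in $|\chi(S)|$. We do not determine the smallest constant that works.

The proofs rely on two known theorems. To state the first, let $\Omega$ be the component of the domain of discontinuity of $M(X,Y)$ that covers $X$. The Schwarzian derivative of a conformal map from the unit disk onto $\Omega$ descends to a holomorphic quadratic differential $\varphi(X,Y)$ on $X$. The following formula comes from work of Takhtajan and Teo \cite{TT03} and Krasnov and Schlenker \cite{KS}. For this normalization, see \cite[Sec.~3]{BBB} and \cite[Sec.~2]{KM}.

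\begin{theorem}\label{Variation theorem}
The function $V$ is smooth, $V(Y,Y)=0$, and the derivative of $V(\,\cdot\,,Y)$ at $X$ in the direction of a Beltrami differential $\mu$ is
\[
\re\int_X\varphi(X,Y)\,\mu\;dx\,dy .
\]
\end{theorem}

Sign conventions vary in the literature. Here $\mu$ is tangent to the family of conformal structures $|dz+t\mu\,d\bar z|$, and the sign is the one compatible with $V\geq0$, as the computation in Lemma \ref{Hessian lemma} confirms.

The second theorem collects standard facts about von Neumann traces \cite{Atiyah}, \cite[Ch.~1]{Luck} and the Fuglede--Kadison determinant \cite{FK}. Suppose a group $\Gamma$ acts freely, properly discontinuously, cocompactly and conformally on a possibly disconnected Riemann surface, with relatively compact fundamental domain $F$. Let $\cH$ be a closed invariant space of complex-valued $L^2$ one-forms, with orthonormal basis $(e_j)$, and put $\dim_\Gamma\cH=\sum_j\int_F|e_j|^2$. We call $\cH$ a \emph{finite module} if $0<\dim_\Gamma\cH<\infty$. We use the same name for any unitary representation of $\Gamma$ with a bounded equivariant isomorphism onto such a space.

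\begin{theorem}\label{Trace theorem}
Let $\cH$ be a finite module.
\begin{enumerate}
\item The bounded equivariant operators on $\cH$ form a von Neumann algebra with a faithful normal trace $\Tr$, and $\Tr(1)=\dim_\Gamma\cH$. The trace is preserved by bounded equivariant isomorphisms of finite modules.
\item Suppose $\cH$ is a space of forms as above, $P$ is the orthogonal projection onto it, and $m$ is a bounded equivariant endomorphism of the complexified cotangent bundle. Then
\[
\Tr(Pm|_{\cH})=\sum_j\int_F\langle me_j,e_j\rangle .
\]
\item Put $\tau=\Tr/\dim_\Gamma\cH$. Then $\Delta(A):=\exp\tau(\log|A|)$ is multiplicative on invertible equivariant operators, and $\Delta(A)\leq\tau(|A|)$.
\end{enumerate}
\end{theorem}

The proof of the main result goes as follows. As in the finite-volume estimates of Agol, Storm and Thurston \cite{AST}, we compare an object glued from two pieces with the doubles of those pieces. The sphere at infinity of $M(X,Y)$ is obtained by cutting the doubles of the universal covers of $X$ and $Y$ along their circles of reflection and regluing. On the space of boundary values along the circle, the Dirichlet energy of the reglued sphere is the average of the energies of the two doubles. We show that $V/c$ is the logarithm of its determinant relative to either double. The triangle inequality then becomes a Cauchy--Schwarz inequality for operators.

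This determinant formula is the counterpart for surface groups of the identity of Takhtajan and Teo \cite{TT06} between the universal Liouville action and the Fredholm determinant of the Grunsky operator. That action was identified with a renormalized volume in \cite{BBVW,Martino}. Those results concern Weil--Petersson curves, which non-circular quasi-Fuchsian limit sets never are, so we give a direct proof. It uses the period map of Nag and Sullivan \cite{NS} and a kernel computation going back to Bergman and Schiffer \cite{BS}. A related formula in finite volume is that of L\"uck and Schick \cite{LS}. On the operator side, the closest results are those of Sra \cite{Sra} for matrices and Zhang \cite{Zhang} for tracial algebras, who show that the square root of the log-determinant divergence is a metric. For the operators that arise here we need the stronger inequality of Theorem \ref{Main theorem polarizations}.

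Section \ref{polarization section} proves that operator inequality, and Section \ref{main section} proves the main theorem. Section \ref{applications section} contains the applications to the Weil--Petersson metric and to mapping tori. Section \ref{other functions section} considers which other functions of $V$ are metrics.

\section{The main theorem for polarizations}\label{polarization section}

\subsection{Definitions and statement of the theorem}

Let $H$ be a finite module. Call an inner product on $H$ \emph{admissible} if it is $\Gamma$-invariant and defines the topology of $H$. By Theorem \ref{Trace theorem}(1), the trace $\tau$ is the same for all admissible inner products.

So is $\Delta$. Indeed, if $q$ and $q'=q(\,\cdot\,,R\,\cdot\,)$ are admissible, then $A\mapsto R^{1/2}AR^{-1/2}$ preserves the trace and carries $q'$-adjoints to $q$-adjoints. Hence $\Delta_{q'}(A)=\Delta_q(R^{1/2}AR^{-1/2})=\Delta_q(A)$.

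\begin{definition}
Fix a bounded $\Gamma$-invariant sesquilinear form $\omega$ on $H$. A \emph{polarization} of $(H,\omega)$ is a bounded equivariant operator $J$ such that $J^2=-1$ and
\[
q_J(a,b):=\omega(a,Jb)
\]
is an admissible inner product. For two polarizations we define
\[
K(J,J'):=\Delta\left(\frac{J+J'}{2}\right).
\]
\end{definition}

We will see below that $J+J'$ is invertible, so that $K$ is defined.

\begin{theorem}\label{Main theorem polarizations}
We have $K\geq1$, and $\arccosh K$ is a metric on the set of polarizations of $(H,\omega)$.
\end{theorem}

\begin{example}
Let $\Gamma$ be trivial, let $H=\mathbb C^2$, and let $\omega(a,b)=a_1\bar b_2-a_2\bar b_1$. For real $r$, the matrix
\[
J_r=\begin{pmatrix}0&-e^{-2r}\\ e^{2r}&0\end{pmatrix}
\]
is a polarization. Here $\Delta=|\det|^{1/2}$, and $K(J_r,J_{r'})=\cosh(r-r')$. So the triangle inequality in Theorem \ref{Main theorem polarizations} can be an equality.
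\end{example}

\subsection{Proof of the main theorem for polarizations}

Fix a polarization $J_0$, and take adjoints with respect to $q_{J_0}$. Since $J_0^2=-1$, we have $\Delta(J_0)=1$. For any polarization $J$, put $A_J=J_0^{-1}J$. Then $q_J(a,b)=q_{J_0}(a,A_Jb)$, so $A_J$ is positive and invertible. It follows that $J+J'=J_0(A_J+A_{J'})$ is invertible and that
\begin{equation}\label{K in terms of A}
K(J,J')=\Delta\left(\frac{A_J+A_{J'}}2\right).
\end{equation}
Let $s_J=(A_J-1)(A_J+1)^{-1}$. This operator is self-adjoint with norm less than $1$, and $A_J=(1+s_J)(1-s_J)^{-1}$.

\begin{lemma}\label{Two point lemma}
For every polarization $J$,
\[
K(J,J_0)=\Delta(1-s_J)^{-1}\qquad\text{and}\qquad\tau(s_J^2)\leq1-K(J,J_0)^{-2}.
\]
\end{lemma}

\begin{proof}
The first identity follows from \eqref{K in terms of A}, since $(1+A_J)/2=(1-s_J)^{-1}$. Because $J^{-1}=-J$ and $J_0^{-1}=-J_0$, we have
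\[
J_0A_JJ_0^{-1}=JJ_0^{-1}=J^{-1}J_0=A_J^{-1}.
\]
Hence $J_0s_JJ_0^{-1}=-s_J$, and so $\Delta(1+s_J)=\Delta(1-s_J)$. Theorem \ref{Trace theorem}(3) now gives
\[
K(J,J_0)^{-2}=\Delta(1-s_J^2)\leq1-\tau(s_J^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main theorem polarizations}]
Clearly $K$ is symmetric and $K(J_0,J_0)=1$. Lemma \ref{Two point lemma} shows that $K(J,J_0)\geq1$. If equality holds, then $\tau(s_J^2)=0$, so $s_J=0$ by faithfulness, and $J=J_0$.

Now let $J,J'$ be polarizations. Write $s=s_J$ and $t=s_{J'}$, and define $x,y\geq0$ by $K(J,J_0)=\cosh x$ and $K(J',J_0)=\cosh y$. We have
\[
(1-s)\,\frac{A_J+A_{J'}}2\,(1-t)=\frac{(1+s)(1-t)+(1-s)(1+t)}2=1-st .
\]
Taking determinants and using Lemma \ref{Two point lemma},
\begin{equation}\label{cocycle equation}
K(J,J')=\cosh x\,\cosh y\;\Delta(1-st).
\end{equation}
Write $1-st=u|1-st|$ with $u$ an equivariant unitary. By Theorem \ref{Trace theorem}(3), the Cauchy--Schwarz inequality for $\tau$, and Lemma \ref{Two point lemma},
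\[
\Delta(1-st)\leq\tau\big(u^*(1-st)\big)\leq1+|\tau(u^*st)|\leq1+\tau(s^2)^{1/2}\tau(t^2)^{1/2}\leq1+\tanh x\tanh y .
\]
Substituting into \eqref{cocycle equation} gives $K(J,J')\leq\cosh(x+y)$. Since $J_0$ was arbitrary, this is the triangle inequality.
\end{proof}

\section{The main theorem for quasi-Fuchsian manifolds}\label{main section}

\subsection{Definitions and statement of the theorem}

\begin{theorem}\label{Main theorem}
The function $d_V=\arccosh(e^{V/c})$ is a metric on $\cT$, invariant under the mapping class group.
\end{theorem}

To apply Section \ref{polarization section}, we attach a polarization to each conformal structure. Write $S=U/\Gamma$, where $U$ is the unit disk and $\Gamma$ is a Fuchsian group. In this section, $X$ and $Y$ denote smooth conformal structures on $S$, their lifts to $U$, and the points of $\cT$ that they represent.

For $W=U$ or $W=\Chat$, let $E(W)$ be the space of closed complex-valued $L^2$ one-forms on $W$. Equivalently, $E(W)=\{du: u\in W^{1,2}(W)\}$. For an open set $W\subset\Chat$, let $E_0(W)$ be the $L^2$ closure of $\{du:u\in C^\infty_c(W)\}$. We extend its elements by zero when convenient.

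\begin{construction}\label{Polarization construction}
Let $H=E(U)/E_0(U)$. By the Sobolev trace theorem, $du$ and $dv$ have the same class in $H$ exactly when the boundary values of $u$ and $v$ differ by a constant. Define
\[
\omega([\alpha],[\beta])=\int_U\alpha\wedge\bar\beta .
\]
This is well defined because $\alpha$ and $\beta$ are closed.

A conformal structure $X$ has a Hodge star $*_X$ on one-forms, and hence an inner product $\langle\alpha,\beta\rangle_X=\int_U\alpha\wedge*_X\bar\beta$. As $S$ is compact, these inner products all give equivalent norms. The orthogonal complement of $E_0(U)$ in $E(U)$ consists of the \emph{$X$-harmonic} forms, that is, the $L^2$ forms $\alpha$ for which both $\alpha$ and $*_X\alpha$ are closed. This space maps isomorphically onto $H$, and it is preserved by $*_X$. Let $J_X$ be the operator on $H$ induced by $*_X$. Then $J_X^2=-1$, and
\[
q_X(a,b):=\omega(a,J_Xb)
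\]
is the inner product of the $X$-harmonic representatives of $a$ and $b$.

For the standard structure on $U$, the forms $\sqrt{n/2\pi}\,z^{n-1}dz$ with $n\geq1$ and their conjugates are an orthonormal basis of the harmonic forms. Their energy densities sum to $\rho^2\,dx\,dy/2\pi$. So $H$ is a finite module with
\[
\dim_\Gamma H=|\chi(S)|,
\]
and every $J_X$ is a polarization of $(H,\omega)$.
\end{construction}

Theorem \ref{Main theorem} will follow from the next formula.

\begin{proposition}\label{Determinant proposition}
For all $X$ and $Y$, we have $V(X,Y)=c\log K(J_X,J_Y)$.
\end{proposition}

\subsection{Doubling and regluing}

Let $\kappa(z)=1/\bar z$, which commutes with $\Gamma$, and let $U^*=\kappa(U)$. Denote by $X\cup\overline Y$ the measurable conformal structure on $\Chat$ that equals $X$ on $U$ and the reflection of $Y$ on $U^*$. Thus $X\cup\overline X$ is the double of $X$, and $X\cup\overline Y$ is glued from half of the double of $X$ and half of the double of $Y$. The corresponding norm on one-forms is
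\[
\|\alpha\|_{X,Y}^2=\|\alpha_1\|_X^2+\|\alpha_2\|_Y^2,\qquad\text{where }\alpha_1=\alpha|_U\text{ and }\alpha_2=(\kappa^*\alpha)|_U .
\]
Put $N=E_0(U)\oplus E_0(U^*)$, and let $\cH_{X,Y}$ be the orthogonal complement of $N$ in $E(\Chat)$ for this norm.

\begin{lemma}\label{Regluing lemma}
The map $\alpha\mapsto[\alpha_1]$ induces an equivariant isomorphism $E(\Chat)/N\to H$. It carries the quotient inner product defined by $X\cup\overline Y$ to $q_X+q_Y$. In particular, it is an isometry from $\cH_{X,Y}$ onto $(H,q_X+q_Y)$.
\end{lemma}

\begin{proof}
Let $u_1,u_2\in W^{1,2}(U)$. The function equal to $u_1$ on $U$ and to $u_2\circ\kappa$ on $U^*$ lies in $W^{1,2}(\Chat)$ exactly when $u_1$ and $u_2$ have the same boundary values. So $\alpha\mapsto(\alpha_1,\alpha_2)$ identifies $E(\Chat)$ with the set of pairs in $E(U)\oplus E(U)$ that satisfy $[\alpha_1]=[\alpha_2]$. It identifies $N$ with $E_0(U)\oplus E_0(U)$. A pair is orthogonal to $N$ exactly when $\alpha_1$ is $X$-harmonic and $\alpha_2$ is $Y$-harmonic, and the lemma follows.
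\end{proof}

In particular, the two doubles induce the inner products $2q_X$ and $2q_Y$ on $H$, and the reglued sphere induces their average.

By the measurable Riemann mapping theorem, there is a quasiconformal homeomorphism $w$ of $\Chat$ that is conformal from $X\cup\overline Y$ to the standard structure. It conjugates $\Gamma$ to the quasi-Fuchsian group of $M(X,Y)$. Put $\Omega=w(U)$ and $\Omega^*=w(U^*)$, and normalize so that $\infty\in\Omega^*$.

Pulling back by $w$ is an isometry from the standard $L^2$ norm on one-forms to $\|\cdot\|_{X,Y}$. It preserves $E(\Chat)$, by the quasiconformal invariance of $W^{1,2}(\Chat)$. It takes $E_0(\Omega)$ onto $E_0(U)$ and $E_0(\Omega^*)$ onto $E_0(U^*)$, since $w$ is a diffeomorphism away from the unit circle. We may therefore identify
\begin{equation}\label{straightened space}
\cH_{X,Y}=E(\Chat)\ominus\big(E_0(\Omega)\oplus E_0(\Omega^*)\big),
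\end{equation}
where the right side has the standard norm. Its elements are differentials of functions that are harmonic on $\Omega\cup\Omega^*$. It is invariant under complex conjugation, so it has an orthonormal basis $(du_j)$ with each $u_j$ real.

\begin{lemma}\label{Kernel lemma}
Let $h:\Omega\to U$ be a conformal isomorphism, with Schwarzian derivative $\cS h$. Then $\sum_j|\partial_zu_j|^2$ is locally bounded on $\Omega$, and
\[
\sum_j(\partial_zu_j)^2=\frac{\cS h}{24\pi}.
\]
\end{lemma}

\begin{proof}
Consider the Green's functions of the plane and of $\Omega$,
\[
G(z,\zeta)=-\frac1{2\pi}\log|z-\zeta|,\qquad G_\Omega(z,\zeta)=-\frac1{2\pi}\log\left|\frac{h(z)-h(\zeta)}{1-h(z)\overline{h(\zeta)}}\right|.
\]
Their difference
\begin{equation}\label{regular part}
R(z,\zeta)=G(z,\zeta)-G_\Omega(z,\zeta)=\frac1{2\pi}\log\left|\frac{h(z)-h(\zeta)}{z-\zeta}\right|-\frac1{2\pi}\log\big|1-h(z)\overline{h(\zeta)}\big|
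\end{equation}
is smooth on $\Omega\times\Omega$ and harmonic in each variable.

Let $\psi\in C_c^\infty(\Omega)$ be real with $\int\psi=0$. The potential $G\psi$ is smooth on $\Chat$, and $d(G\psi)$ represents the functional $du\mapsto\int u\psi$ on $E(\Chat)$. On $E_0(\Omega)$ the same functional is represented by $d(G_\Omega\psi)$, and on $E_0(\Omega^*)$ it vanishes. Hence on $\cH_{X,Y}$ it is represented by $d(G\psi-G_\Omega\psi)$. If $\psi'$ is a second such function, Parseval's identity gives
\[
\sum_j\Big(\int u_j\psi\Big)\Big(\int u_j\psi'\Big)=\iint R(z,\zeta)\,\psi(z)\,\psi'(\zeta).
\]
By bilinearity, this also holds for complex $\psi$ and $\psi'$ of integral zero.

Fix $z_0\in\Omega$. Take $\psi=-\partial_z\eta$, where $\eta$ is a smooth radial function of integral one supported in a small disk centered at $z_0$. By the mean value property, $\int u\psi=\partial_zu(z_0)$ for every $u$ harmonic on $\Omega$. The choice $\psi'=\bar\psi$ then gives $\sum_j|\partial_zu_j(z_0)|^2=\partial_z\partial_{\bar\zeta}R(z_0,z_0)$, which is locally bounded. The choice $\psi'=\psi$ gives
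\[
\sum_j\partial_zu_j(z_0)^2=\partial_z\partial_\zeta R(z_0,z_0).
\]
The operator $\partial_z\partial_\zeta$ annihilates the last term of \eqref{regular part}, so
\[
\partial_z\partial_\zeta R=\frac1{4\pi}\left(\frac{h'(z)h'(\zeta)}{(h(z)-h(\zeta))^2}-\frac1{(z-\zeta)^2}\right).
\]
The expression in parentheses tends to $\cS h(z)/6$ as $\zeta\to z$.
\end{proof}

\subsection{Proof of the main theorem for quasi-Fuchsian manifolds}

\begin{proof}[Proof of Proposition \ref{Determinant proposition}]
Both sides vanish when $X=Y$, and any two smooth conformal structures are joined by a smooth path. So it suffices to fix $Y$, take a smooth path $X_t$ through an arbitrary structure $X_0=X$, and compare the derivatives of the two sides at $t=0$.

Define
\[
C_t=(J_X+J_Y)^{-1}(J_{X_t}+J_Y),
\qquad\text{so that}\qquad
(q_{X_t}+q_Y)(a,b)=(q_X+q_Y)(a,C_tb).
\]
Then $C_t$ is positive for $q_X+q_Y$, and the multiplicativity of $\Delta$ gives
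\begin{equation}\label{difference equation}
c\log K(J_{X_t},J_Y)-c\log K(J_X,J_Y)=c\log\Delta(C_t)=3\pi\Tr\log C_t .
\end{equation}

The inner product of $X_t\cup\overline Y$ on one-forms equals $\langle\,\cdot\,,m_t\,\cdot\,\rangle_{X,Y}$, where $m_t$ is a positive equivariant bundle endomorphism that is the identity over $U^*$. Since $S$ is compact, $m_t=1+t\dot m+O(t^2)$ uniformly. Compress $m_t$ to $E(\Chat)=\cH_{X,Y}\oplus N$, and write the result as a block matrix $(m_{ik})$. The quotient inner product on $E(\Chat)/N\cong\cH_{X,Y}$ is represented by the Schur complement $m_{11}-m_{12}m_{22}^{-1}m_{21}$. By Lemma \ref{Regluing lemma}, this operator corresponds to $C_t$. The off-diagonal blocks are $O(t)$, so
\[
C_t=1+t\,P\dot m|_{\cH_{X,Y}}+O(t^2)
\]
in operator norm, where $P$ is the orthogonal projection onto $\cH_{X,Y}$. Thus the derivative of \eqref{difference equation} at $t=0$ is $3\pi\Tr(P\dot m|_{\cH_{X,Y}})$.

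We compute this trace using \eqref{straightened space}. On $\Omega$, the structure $X_t$ is $|dz+\mu_t\,d\bar z|$ with $\mu_t=t\mu+O(t^2)$, and $\mu$ represents the velocity of $X_t$ in $\cT$. The $X_t$-energy density of a real function $u$ is
\[
\frac{4\,|\partial_{\bar z}u-\mu_t\,\partial_zu|^2}{1-|\mu_t|^2}\;dx\,dy .
\]
Its derivative at $t=0$, which is the density $\langle\dot m\,du,du\rangle$, equals $-8\re\big(\mu\,(\partial_zu)^2\big)\,dx\,dy$. Let $F\subset\Omega$ be a relatively compact fundamental domain. Since $\dot m$ vanishes over $\Omega^*$, Theorem \ref{Trace theorem}(2) and Lemma \ref{Kernel lemma} give
\[
3\pi\Tr(P\dot m|_{\cH_{X,Y}})=-24\pi\sum_j\re\int_F\mu\,(\partial_zu_j)^2\,dx\,dy=-\re\int_F\mu\,\cS h\;dx\,dy .
\]
The local bound in Lemma \ref{Kernel lemma} justifies exchanging the sum and the integral.

Finally, the chain rule for the Schwarzian derivative gives $(\cS(h^{-1})\circ h)\,(h')^2=-\cS h$. So $\varphi(X,Y)$ lifts to $-\cS h\,dz^2$ on $\Omega$. The derivative of \eqref{difference equation} is therefore $\re\int_X\varphi(X,Y)\mu\,dx\,dy$. By Theorem \ref{Variation theorem}, this is the derivative of $V(X_t,Y)$.
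\end{proof}

\begin{proof}[Proof of Theorem \ref{Main theorem}]
By Proposition \ref{Determinant proposition}, $d_V(X,Y)=\arccosh K(J_X,J_Y)$ for any smooth representatives $X$ and $Y$. By Theorem \ref{Main theorem polarizations}, we have $V\geq0$, and $d_V$ is symmetric and satisfies the triangle inequality.

Suppose $d_V(X,Y)=0$. Then $X$ is a minimum of $V(\,\cdot\,,Y)$, so $\varphi(X,Y)=0$ by Theorem \ref{Variation theorem}. Hence $\Omega$ is a round disk, $M(X,Y)$ is Fuchsian, and $X=Y$ in $\cT$.

Applying a mapping class to both $X$ and $Y$ changes only the marking of $M(X,Y)$, so $d_V$ is invariant.
\end{proof}

\begin{remark}\label{Covering remark}
Under a $k$-sheeted cover of $S$, the differential $\varphi(X,Y)$ pulls back, so Theorem \ref{Variation theorem} shows that $V$ is multiplied by $k$. So is $c$. Hence the embedding of Teichm\"uller spaces induced by a finite cover is isometric for $d_V$.
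\end{remark}

\section{Applications to Teichm\"uller theory}\label{applications section}

\subsection{The Weil--Petersson metric}

At small scale $d_V$ is governed by the Hessian of $V$ along the diagonal, which was computed in \cite{KS}. We repeat the computation to fix the constant.

\begin{lemma}\label{Hessian lemma}
As $d_{\WP}(X,Y)\to0$ with $X$ in a compact set, we have uniformly
\[
V(X,Y)=\left(\tfrac14+o(1)\right)d_{\WP}(X,Y)^2\qquad\text{and}\qquad d_V(X,Y)=\big(1+o(1)\big)\frac{d_{\WP}(X,Y)}{\sqrt{2c}} .
\]
\end{lemma}

\begin{proof}
Write $D_1$ and $D_2$ for derivatives in the two variables. Both $V$ and $D_1V$ vanish on the diagonal. Differentiating along the diagonal gives $D_1D_1V=-D_2D_1V$ there.

Let $\mu$ be a harmonic Beltrami differential on $X$, and let $Y_t$ be the structure with Beltrami coefficient $t\mu$. By the theorem of Ahlfors and Weill \cite{AW}, $\varphi(X,Y_t)=-\frac t2\rho^2\bar\mu$ for small real $t$. So Theorem \ref{Variation theorem} gives
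\[
D_1D_1V(\mu,\mu)=-D_2D_1V(\mu,\mu)=\frac12\int_X|\mu|^2\rho^2\,dx\,dy=\frac12\|\mu\|_{\WP}^2 .
\]
The first estimate follows from Taylor's theorem. The second follows from $V=c\log\cosh d_V$.
\end{proof}

\begin{theorem}\label{WP theorem}
The metric $d_V$ induces the usual topology on $\cT$, and its length metric is $d_{\WP}/\sqrt{2c}$. For all $X,Y\in\cT$,
\begin{equation}\label{WP bound}
V(X,Y)\leq c\log\cosh\frac{d_{\WP}(X,Y)}{\sqrt{2c}}\leq\min\left\{\tfrac14\,d_{\WP}(X,Y)^2,\ \sqrt{3\pi(g-1)}\;d_{\WP}(X,Y)\right\},
\end{equation}
and the constant $1/4$ cannot be lowered.
\end{theorem}

\begin{proof}
By Lemma \ref{Hessian lemma}, the $d_V$-length of any path that is continuous in the usual topology is its Weil--Petersson length divided by $\sqrt{2c}$. The triangle inequality then gives
\begin{equation}\label{Lipschitz bound}
d_V\leq d_{\WP}/\sqrt{2c},
\end{equation}
which is the first inequality in \eqref{WP bound}. The second follows from $\log\cosh x\leq\min\{x^2/2,x\}$ and $c/2=3\pi(g-1)$. Lemma \ref{Hessian lemma} shows that $1/4$ is sharp.

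It remains to compare the topologies. By \eqref{Lipschitz bound}, ordinary convergence implies convergence for $d_V$. By \eqref{Lipschitz bound} and the triangle inequality, $d_V(\,\cdot\,,Y)$ is $(2c)^{-1/2}$-Lipschitz for $d_{\WP}$. Differentiating $V=c\log\cosh d_V$ at $X\neq Y$ and using Theorem \ref{Variation theorem}, we obtain
\[
\|\varphi(X,Y)\|_2\leq\sqrt{c/2}\;\tanh d_V(X,Y).
\]
So if $d_V(X,Y_n)\to0$, then $\varphi(X,Y_n)\to0$. The map $Y\mapsto\varphi(X,Y)$ is the Bers embedding, and hence $Y_n\to X$. The two topologies therefore have the same continuous paths, which proves the claim about the length metric.
\end{proof}

\subsection{Mapping tori}

Let $\psi$ be a pseudo-Anosov mapping class, and let $N_\psi$ be its mapping torus. A chain of conformal structures running from $X_0$ to $\psi X_0$ gives a cycle of quasi-Fuchsian pieces, and their volumes bound the volume of $N_\psi$.

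\begin{theorem}\label{Mapping torus theorem}
For every $X\in\cT$,
\[
\lim_{n\to\infty}\frac{c}{n}\,d_V(X,\psi^nX)=\vol(N_\psi).
\]
If $X_0,\dots,X_k\in\cT$ and $X_k=\psi X_0$, then
\[
\vol(N_\psi)\leq c\sum_{i=1}^k\arccosh\left(e^{V(X_{i-1},X_i)/c}\right).
\]
\end{theorem}

\begin{proof}
Since $d_V$ is an invariant metric, the limit exists, is independent of $X$, and is at most $c\,d_V(X,\psi X)$ for every $X$.

Take $X$ on the Teichm\"uller axis of $\psi$. By \cite[Sec.~4]{KM} (see also \cite{BB}), the volume of the convex core of $M(\psi^{-n}X,\psi^nX)$, divided by $2n$, tends to $\vol(N_\psi)$. This volume differs from $V(X,\psi^{2n}X)$ by a bounded amount \cite[Thm.~1.1]{Schlenker}. Also $0\leq c\,d_V-V\leq c\log2$, by the definition of $d_V$. This identifies the limit. The second statement follows from the triangle inequality.
\end{proof}

Taking $k=1$ and using \eqref{Lipschitz bound} gives the following. The first bound has no additive error, and it is positive for every $\psi$. The second improves the constant in the Weil--Petersson bound of \cite{KM,BB} by a factor of $\sqrt3$.

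\begin{corollary}
For every $X\in\cT$,
\[
V(X,\psi X)\geq c\log\cosh\frac{\vol(N_\psi)}c\qquad\text{and}\qquad\vol(N_\psi)\leq\sqrt{3\pi(g-1)}\;d_{\WP}(X,\psi X).
\]
\qed
\end{corollary}

\section{Other functions of the volume}\label{other functions section}

The function $\arccosh(e^{v/c})$ is asymptotic to $\sqrt{2v/c}$ at zero and to $v/c$ at infinity. We first show that both orders are extreme.

\begin{proposition}\label{Growth proposition}
Suppose $f:[0,\infty)\to[0,\infty)$ is nondecreasing and $f\circ V$ is a metric on $\cT$. Then there is an $a>0$ such that $f(v)\geq a\sqrt v$ for $v\leq1$ and $f(v)\leq v/a$ for $v\geq1$.
\end{proposition}

\begin{proof}
Suppose $X\neq Y$ are joined by a path of Weil--Petersson length $\ell$, and let $v>0$. Cut the path into $\lceil\ell/(2\sqrt v)\rceil$ arcs of length at most $2\sqrt v$. By \eqref{WP bound}, the value of $V$ on the endpoints of each arc is at most $v$. Hence
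\begin{equation}\label{chain bound}
0<f(V(X,Y))\leq\left(\frac{\ell}{2\sqrt v}+1\right)f(v).
\end{equation}
Fixing $X$ and $Y$ and letting $v$ vary in $(0,1]$ proves the first bound.

By \cite{Brock,Schlenker}, $V$ is unbounded and $d_{\WP}\leq C(V+1)$ for a constant $C$ depending on $S$. So every $v'\geq1$ equals $V(X,Y)$ for some pair joined by a path of length at most $3Cv'$. Applying \eqref{chain bound} with $v=1$ proves the second bound.
\end{proof}

\begin{theorem}\label{Power theorem}
Let $\alpha>0$. Then $V^\alpha$ is a metric on $\cT$ if and only if $\alpha\leq1/2$.
\end{theorem}

\begin{proof}
Proposition \ref{Growth proposition} rules out $\alpha>1/2$. For the converse, note that
\[
\frac{\log\cosh x}{x^2}=\int_0^1r\,\frac{\tanh(rx)}{rx}\,dr
\]
is decreasing in $x>0$. So the increasing function $\sqrt{\log\cosh x}$ is subadditive, and $\sqrt V=\sqrt{c\log\cosh d_V}$ is a metric by Theorem \ref{Main theorem}. A power of a metric with exponent in $(0,1]$ is again a metric.
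\end{proof}

Finally, we consider changing the constant $c$.

\begin{theorem}\label{Constant theorem}
The set of $b>0$ for which $\arccosh(e^{V/b})$ is a metric on $\cT$ is a ray $[b(S),\infty)$. There is a universal constant $\varepsilon>0$ such that
\[
\varepsilon\,|\chi(S)|\leq b(S)\leq3\pi|\chi(S)|.
\]
\end{theorem}

\begin{proof}
The set contains $c$ by Theorem \ref{Main theorem}, and it is closed in $(0,\infty)$. Replacing $b$ by $b/\theta$, with $0<\theta<1$, composes the metric with $k(x)=\arccosh(\cosh^\theta x)$. Writing $u=\cosh^{-2}x$, we find
\[
k'(x)=\theta\sqrt{\frac{1-u}{1-u^\theta}} .
\]
This is increasing in $u$, because $u^\theta$ is concave, and so it is decreasing in $x$. Thus $k$ is increasing and concave with $k(0)=0$, and composing with $k$ preserves metrics. So the set is closed under increasing $b$.

For the lower bound, suppose $b$ is in the set. Since $\cosh(x+y)\leq2\cosh x\cosh y$, all triples in $\cT$ satisfy
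\[
V(X,Z)-V(X,Y)-V(Y,Z)\leq b\log2 .
\]
By Theorem \ref{Power theorem} with $\alpha=1$, there is a triple in genus two for which the left side equals some $\delta>0$. The surface $S$ is a $(g-1)$-sheeted cover of the genus two surface. By Remark \ref{Covering remark}, the left side equals $(g-1)\delta$ for the lifted triple. Hence $b\geq\delta\,|\chi(S)|/(2\log2)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AST} I.~Agol, P.~Storm and W.~Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, with an appendix by N.~Dunfield, J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem{AW} L.~Ahlfors and G.~Weill, \emph{A uniqueness theorem for Beltrami equations}, Proc. Amer. Math. Soc. \textbf{13} (1962).

\bibitem{Atiyah} M.~Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque \textbf{32--33} (1976).

\bibitem{BS} S.~Bergman and M.~Schiffer, \emph{Kernel functions and conformal mapping}, Compositio Math. \textbf{8} (1951).

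\bibitem{BBB} M.~Bridgeman, J.~Brock and K.~Bromberg, \emph{Schwarzian derivatives, projective structures, and the Weil--Petersson gradient flow for renormalized volume}, Duke Math. J. \textbf{168} (2019).

\bibitem{BBVW} M.~Bridgeman, K.~Bromberg, F.~Vargas Pallete and Y.~Wang, \emph{Universal Liouville action as a renormalized volume and its gradient flow}, Duke Math. J. \textbf{174} (2025).

\bibitem{Brock} J.~Brock, \emph{The Weil--Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{BB} J.~Brock and K.~Bromberg, \emph{Inflexibility, Weil--Petersson distance, and volumes of fibered 3-manifolds}, Math. Res. Lett. \textbf{23} (2016).

\bibitem{DHM} K.~Delp, D.~Hoffoss and J.~Manning (eds.), \emph{Problems in groups, geometry, and three-manifolds}, arXiv:1512.04620.

\bibitem{FK} B.~Fuglede and R.~Kadison, \emph{Determinant theory in finite factors}, Ann. of Math. \textbf{55} (1952).

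\bibitem{KM} S.~Kojima and G.~McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. \textbf{22} (2018), arXiv:1411.6350.

\bibitem{KS} K.~Krasnov and J.-M.~Schlenker, \emph{On the renormalized volume of hyperbolic 3-manifolds}, Comm. Math. Phys. \textbf{279} (2008).

\bibitem{Luck} W.~L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem{LS} W.~L\"uck and T.~Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. \textbf{9} (1999).

\bibitem{Martino} D.~Martino, \emph{Comparison between renormalized volume and area in the Weil--Petersson topology}, arXiv:2609.03723.

\bibitem{Masai} H.~Masai, \emph{Compactification and distance on Teichm\"uller space via renormalized volume}, arXiv:2108.06059.

\bibitem{NS} S.~Nag and D.~Sullivan, \emph{Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle}, Osaka J. Math. \textbf{32} (1995).

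\bibitem{Schlenker} J.-M.~Schlenker, \emph{The renormalized volume and the volume of the convex core of quasifuchsian manifolds}, Math. Res. Lett. \textbf{20} (2013); revised version at arXiv:1109.6663.

\bibitem{Sra} S.~Sra, \emph{Positive definite matrices and the S-divergence}, Proc. Amer. Math. Soc. \textbf{144} (2016).

\bibitem{TT03} L.~Takhtajan and L.-P.~Teo, \emph{Liouville action and Weil--Petersson metric on deformation spaces, global Kleinian reciprocity and holography}, Comm. Math. Phys. \textbf{239} (2003).

\bibitem{TT06} L.~Takhtajan and L.-P.~Teo, \emph{Weil--Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. \textbf{183} (2006).

\bibitem{Zhang} T.~Zhang, \emph{Metric properties: from $S$-divergence to quantum Jensen divergence}, arXiv:2602.08164.

\end{thebibliography}

\end{document}
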